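\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage{hyperref}

\newcommand{\sE}{\mathscr{E}}
\newcommand{\sF}{\mathscr{F}}
\newcommand{\sG}{\mathscr{G}}
\newcommand{\sI}{\mathscr{I}}
\newcommand{\sL}{\mathscr{L}}
\newcommand{\sO}{\mathscr{O}}
\newcommand{\sV}{\mathscr{V}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ev}{ev}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{fact}[thm]{Fact}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exmp}[thm]{Example}
\newtheorem{setup}[thm]{Setup}
\numberwithin{equation}{section}

\begin{document}

\title{Varieties whose tangent sheaf is positive at one point}
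\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a conjecture of Fulger and Murayama: in any characteristic, a smooth projective variety whose tangent bundle has positive Seshadri constant at a single point is a projective space. In characteristic zero, the same holds for normal varieties, the point being smooth or an isolated singularity. We also obtain sharp versions for exterior powers of the tangent sheaf. As by-products, we remove the Fano assumption from a theorem of Bauer and Szemberg, and the genericity assumption on the point from a theorem of Cho, Miyaoka and Shepherd-Barron.
\end{abstract}

\maketitle

{\small\tableofcontents}

\section{Introduction}

Let $X$ be a projective variety of dimension $n$ over an algebraically closed field $k$, and let $x\in X$ be a closed point.

By a theorem of Mori (\cite{Mor79}), if $X$ is smooth and $T_X$ is ample, then $X\cong\PP^n$. The positivity of a coherent sheaf $\sE$ at the point $x$ is measured by its Seshadri constant $\eps(\sE;x)$, which depends only on the restrictions of $\sE$ to the curves through $x$ (see Definition \ref{def:seshadri}). For $n\ge 2$, the Seshadri constant of the tangent bundle is $1$ at every point of $\PP^n$, and $0$ at every point of a smooth quadric.

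Fulger and Murayama conjectured that, among smooth projective varieties, the inequality $\eps(T_X;x)>0$ at one point already characterizes $\PP^n$ (\cite[Conjecture 4.9]{FM21}; see also \cite[Conjecture 1.1]{Cha22}). Case (1) of the following theorem is their conjecture.

\begin{thm}\label{thm:intro}
Let $X$ be a normal projective variety of dimension $n\ge 1$ over an algebraically closed field $k$, and let $x\in X$. Assume that one of the following conditions is satisfied.
\begin{enumerate}
\item The variety $X$ is smooth.
\item The field $k$ has characteristic zero, and $x$ is a smooth point or an isolated singular point of $X$.
\end{enumerate}
If $\eps(T_X;x)>0$, then $X\cong\PP^n$.
\end{thm}

We deduce this from a statement about exterior powers, Theorem \ref{thm:main}. Over $\mathbb{C}$, it says that $X\cong\PP^n$ as soon as $\eps(\wedge^rT_X;x)>r-1$ for some $1\le r\le n-1$. Quadrics show that the bound is optimal for each $r$.

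\begin{rem}
No assumption is made on the curves that avoid $x$. In case (2), the singularities are otherwise arbitrary, and $K_X$ need not be $\mathbb{Q}$-Cartier. We do not treat the case where $x$ is a non-isolated singular point.
\end{rem}

\subsection*{Previous results}
Seshadri constants of vector bundles were studied by Hacon in \cite{Hac00}, and the definition for arbitrary coherent sheaves is that of \cite{FM21}. Fulger and Murayama proved their conjecture for Fano manifolds, for surfaces, and for general points in characteristic zero (\cite[Section 4]{FM21}). Chang proved it for smooth projective toric varieties (\cite{Cha22}). Sieder showed that a normal complex projective variety whose tangent sheaf is ample is a projective space (\cite{Sie18}).

There are parallel results for the anticanonical class. Cho, Miyaoka and Shepherd-Barron characterized $\PP^n$ by the degrees of the rational curves through a general point (\cite{CMSB02}; see also \cite{Keb02}). Bauer and Szemberg proved that a complex Fano manifold with $\eps(-K_X;x)>n$ is a projective space (\cite{BS09}). This was extended to singular Fano varieties by Liu and Zhuang (\cite{LZ18}), and to positive characteristic by Zhuang (\cite{Zhu}). Corollary \ref{cor:cmsb} shows that the point need not be general in the first of these theorems. Corollary \ref{cor:bs} shows that, for smooth varieties, the Fano assumption can be dropped in the others.

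\subsection*{Outline of the proof}
One cannot simply move $x$ into general position. For bundles that are not nef, positivity of the Seshadri constant at a special point does not imply positivity at a general point. In fact, the logarithmic analogue of the conjecture fails at points of the boundary (Example \ref{ex:special}). We therefore work at $x$ throughout.

The tools are those of Mori's theory of rational curves. We fix an ample divisor and consider the rational curves of least degree \emph{among those passing through $x$}. Bend-and-break bounds the dimension of their deformation space from above, and this bound needs no information on the sign of $K_X$ along the curves that might split off. The hypothesis at $x$ bounds the same dimension from below.

When $X$ is singular, we compute the lower bound on a resolution to which vector fields lift. The marked point may then move in the fiber over $x$, and the dimension of this fiber is added to the lower bound. Comparing the two bounds shows that $x$ is a smooth point and that our curves sweep out the resolution. It follows that the resolution has Picard number one, so that $X$ is itself a Fano manifold. The final step, which identifies $X$ with $\PP^n$, is Mori's argument from \cite{Mor79}.

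\subsection*{Structure of the paper}
Section \ref{sec:notation} fixes the definitions and states the results that we quote. Section \ref{sec:examples} contains examples. The dimension count is carried out in Section \ref{sec:count}, and projective spaces are recognized in Section \ref{sec:recognition}. Section \ref{sec:proof} contains the proof of Theorem \ref{thm:intro} and some applications.

\section{Notation, conventions and known results}\label{sec:notation}

\subsection{Conventions}
We work over an algebraically closed field $k$ of arbitrary characteristic. Varieties and curves are irreducible and reduced, and points are closed. For a coherent sheaf $\sE$, we write $\PP(\sE):=\mathrm{Proj}(\mathrm{S}^\bullet\sE)$. The tangent sheaf of $X$ is $T_X:=(\Omega^1_X)^*$. Exterior powers and pull-backs are those of coherent sheaves: we take no reflexive hulls and use no orbifold structure.

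\subsection{Seshadri constants}
In this subsection, $\sE$ is a coherent sheaf of positive rank on a projective variety $X$, and $x\in X$.

\begin{defn}[\cite{FM21}]\label{def:seshadri}
Let $p\colon\PP(\sE)\to X$ be the projection and let $\xi$ be the tautological class. The \emph{Seshadri constant} of $\sE$ at $x$ is
$$\eps(\sE;x):=\inf_\Gamma\frac{\xi\cdot\Gamma}{\mult_x p_*\Gamma},$$
where $\Gamma$ runs through the curves in $\PP(\sE)$ that meet $p^{-1}(x)$ and are not contained in it.
\end{defn}

\begin{lemma}\label{lem:quotient}
Let $C\subseteq X$ be a curve through $x$, and let $g\colon B\to C$ be a finite morphism from a smooth projective curve. If $\sL$ is a line bundle on $B$ and $g^*\sE\to\sL$ is a nonzero morphism, then
$$\deg\sL\ge\eps(\sE;x)\cdot\deg g\cdot\mult_xC.$$
In particular, if a morphism of coherent sheaves $\sE\to\sG$ is surjective at $x$, then $\eps(\sG;x)\ge\eps(\sE;x)$.
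\end{lemma}

\begin{proof}
The image of $g^*\sE\to\sL$ is a line bundle $\sL'$ with $\deg\sL'\le\deg\sL$. It defines a lift $h\colon B\to\PP(\sE)$ of $g$, whose image $\Gamma$ is one of the curves in Definition \ref{def:seshadri}. Hence
$$\deg\sL'=\xi\cdot h_*[B]\ge\eps(\sE;x)\cdot\mult_x g_*[B].$$
For the last assertion, apply the inequality to the normalization of a curve in $\PP(\sG)$ and to the pull-back of the tautological line bundle.
\end{proof}

\begin{lemma}\label{lem:degree}
Assume that $\eps:=\eps(\sE;x)>0$. Let $\nu\colon B\to C$ be the normalization of a curve through $x$, let $\sV$ be a nonzero vector bundle on $B$, and let $\nu^*\sE\to\sV$ be a generically surjective morphism. Then every invertible quotient of $\sV$ has degree at least $\eps$. Moreover, $\sV$ is ample, and in particular $\deg\sV>0$.
\end{lemma}

\begin{proof}
The first assertion follows from Lemma \ref{lem:quotient}. Let $\zeta$ be the tautological class on $\PP(\sV)$ and let $F$ be the class of a fiber over $B$. Fix a rational number $0<\delta\le\eps$. Lemma \ref{lem:quotient} gives $\zeta\cdot\Gamma\ge\delta F\cdot\Gamma$ for every curve $\Gamma\subseteq\PP(\sV)$ that dominates $B$. Thus $\zeta-\delta F$ is nef. Since $\zeta+mF$ is ample for $m\gg0$, the class $\zeta$ is ample too. Finally, $\deg\sV=\zeta^{\operatorname{rank}\sV}>0$.
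\end{proof}

\subsection{Rational curves}
For a projective variety $X$ and $x\in X$, we denote by $\Hom(\PP^1,X;x)$ the scheme of morphisms $f\colon\PP^1\to X$ with $f(0)=x$. For a Cartier divisor $H$, we set $H\cdot f:=\deg f^*\sO_X(H)$. Evaluation at $t\in\PP^1$ is denoted by $\ev_t$, and $\sI_0$ is the ideal sheaf of $0\in\PP^1$. The next five facts hold in every characteristic.

\begin{fact}[{\cite{MM86}, \cite[Theorem II.5.8]{Kol96}}]\label{fact:mm}
Let $Y$ be a smooth projective variety, let $A$ be an ample divisor, and let $C\subseteq Y$ be a curve with $K_Y\cdot C<0$. Then every point of $C$ lies on a rational curve of $A$-degree at most $2\dim Y\cdot(A\cdot C)/(-K_Y\cdot C)$.
\end{fact}

\begin{fact}[{\cite[Lemma 3.7]{Deb01}}]\label{fact:closed}
Let $X$ be a projective variety with an ample divisor $H$, and let $d>0$. The union of the rational curves of $H$-degree at most $d$ is closed in $X$.
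\end{fact}

\begin{fact}[{\cite[Theorems II.1.2 and II.1.7]{Kol96}}]\label{fact:deformation}
Let $Y$ be a smooth projective variety of dimension $n$, let $g\colon\PP^1\to Y$ be a morphism, and set $y:=g(0)$. Then
$$\dim_{[g]}\Hom(\PP^1,Y)\ge-K_Y\cdot g+n\quad\text{and}\quad\dim_{[g]}\Hom(\PP^1,Y;y)\ge-K_Y\cdot g.$$
The tangent space to $\Hom(\PP^1,Y;y)$ at $[g]$ is $H^0(\PP^1,g^*T_Y\otimes\sI_0)$. If $H^1(\PP^1,g^*T_Y\otimes\sI_0)=0$, then this scheme is smooth at $[g]$.
\end{fact}

\begin{fact}[{Bend-and-break, \cite[Proposition 3.2]{Deb01}}]\label{fact:bb}
Let $X$ be a projective variety, let $f\colon\PP^1\to X$ be birational onto its image, and let $t\in\PP^1$ be such that $f(t)\ne f(0)$. Assume that the scheme of morphisms that agree with $f$ at $0$ and $t$ has dimension at least $2$ at $[f]$. Then $f_*[\PP^1]$ is numerically equivalent to an effective cycle of rational curves that is reducible or non-reduced and passes through $f(0)$ and $f(t)$.
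\end{fact}

\begin{defn}
Let $X$ be a projective variety with an ample divisor $H$. A nonconstant morphism $f\colon\PP^1\to X$ with $f(0)=x$ is \emph{$H$-minimal at $x$} if $H\cdot f$ is the least degree of a rational curve through $x$.
\end{defn}

Such a morphism is birational onto its image, and it exists whenever $x$ lies on a rational curve. Let $G$ be the $2$-dimensional group of automorphisms of $\PP^1$ that fix $0$.

\begin{fact}[{\cite[Section 3]{Mor79}, \cite[II.2.14 and II.2.16]{Kol96}}]\label{fact:family}
Let $V$ be the normalization of an irreducible component of $\Hom(\PP^1,X;x)$ that consists of morphisms which are $H$-minimal at $x$. Then $V$ is a principal $G$-bundle over a normal projective variety $M$. The associated $\PP^1$-bundle
$$\pi\colon U:=(V\times\PP^1)/G\to M$$
has a section $S:=(V\times\{0\})/G$. Evaluation induces a morphism $e\colon U\to X$ with $e(S)=\{x\}$.
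\end{fact}

The following deep result is not used in the proof of Theorem \ref{thm:intro}, but only in some of its complements.

\begin{fact}[{\cite[Corollary 0.4]{CMSB02}}]\label{fact:cmsb}
Let $X$ be a uniruled complex projective manifold of dimension $n$. If $-K_X\cdot C\ge n+1$ for every rational curve $C$ through a general point of $X$, then $X\cong\PP^n$.
\end{fact}

\subsection{Vector fields and resolutions}
In characteristic zero, local vector fields lift to the functorial resolution.

\begin{fact}[{\cite[Corollary 4.7]{GKK10}}]\label{fact:resolution}
Let $X$ be a normal projective variety in characteristic zero. There is a projective resolution $\beta\colon Y\to X$ that is an isomorphism over $X_{\mathrm{reg}}$ and satisfies $\beta_*T_Y\cong T_X$. By adjunction, we obtain a morphism $\beta^*T_X\to T_Y$, which is an isomorphism over $X_{\mathrm{reg}}$.
\end{fact}

\section{Examples}\label{sec:examples}

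The first example shows that our numerical bounds cannot be improved.

\begin{exmp}\label{ex:quadric}
Let $X\subseteq\PP^N$ be a projective variety, and assume that $\sE(-a)$ is globally generated for some $a\ge0$. The multiplicity of a curve at a point is at most its degree, so that $\eps(\sE;x)\ge a$ for all $x$.

Let $1\le r\le n-1$. On $\PP^n$, the bundle $(\wedge^rT_{\PP^n})(-r)$ is globally generated, and the restriction of $T_{\PP^n}$ to a line is $\sO(2)\oplus\sO(1)^{\oplus n-1}$. Hence $\eps(\wedge^rT_{\PP^n};x)=r$.

On a smooth quadric $Q\subset\PP^{n+1}$, the bundle $(\wedge^rT_Q)(1-r)\cong\Omega_Q^{n-r}(n-r+1)$ is a quotient of $\Omega_{\PP^{n+1}}^{n-r}(n-r+1)|_Q$, and so it is globally generated. The restriction of $T_Q$ to a line is $\sO(2)\oplus\sO(1)^{\oplus n-2}\oplus\sO$. Hence $\eps(\wedge^rT_Q;x)=r-1$.
\end{exmp}

The second example shows that a Seshadri constant may be positive at a special point without being positive at a general point.

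\begin{exmp}\label{ex:special}
Let $\beta\colon X\to\PP^1\times\PP^1$ be the blow-up of a point, with exceptional curve $E$. Let $F_1$ and $F_2$ be the fiber classes of the two rulings. Let $\ell_i\equiv F_i-E$ be the strict transforms of the two fibers through the point. In a chart where $\beta$ is given by $(z,w)=(u,uv)$, we have $u\partial_u=u(\partial_z+v\partial_w)$ and $\partial_v=u\partial_w$. Therefore
$$T_X(-\log E)\cong\beta^*T_{\PP^1\times\PP^1}\otimes\sO_X(-E)\cong\sO_X(L_1)\oplus\sO_X(L_2),\qquad L_i:=2F_i-E\equiv E+2\ell_i.$$
Choose $x\in E\setminus(\ell_1\cup\ell_2)$. We have $L_i\cdot E=1$, and $L_i\cdot C\ge E\cdot C\ge\mult_xC$ for every other curve $C$ through $x$. It follows that $\eps(T_X(-\log E);x)=1$. On the other hand, $L_1\cdot F_1=0$. Thus $\eps(T_X(-\log E);x')\le0$ at a general point $x'$.
\end{exmp}

\section{Preparation for the proof of Theorem \ref{thm:intro}: a dimension count}\label{sec:count}

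Only anticanonical degrees play a role in this section. We work under the following assumptions.

\begin{setup}\label{setup}
Let $X$ be a normal projective variety of dimension $n\ge2$, let $H$ be an ample divisor on $X$, and let $x\in X$. Let $\beta\colon Y\to X$ be a birational morphism from a smooth projective variety. Assume that $\beta$ is an isomorphism over $X^\circ\setminus\{x\}$ for some open neighborhood $X^\circ$ of $x$. Every curve $C$ through $x$ then has a strict transform $\widetilde C\subset Y$. We assume the following.
\begin{enumerate}
\item[(a)] There is a curve $C$ through $x$ with $K_Y\cdot\widetilde C<0$.
\item[(b)] Every rational curve $C$ through $x$ satisfies $-K_Y\cdot\widetilde C\ge n+1$.
\end{enumerate}
\end{setup}

\begin{lemma}\label{lem:existence}
In Setup \ref{setup}, the point $x$ lies on a rational curve.
\end{lemma}

\begin{proof}
Let $C$ be as in (a), and choose an ample divisor $A$ on $Y$ such that $A-\beta^*H$ is ample. Let $c\in C\cap X^\circ$ be different from $x$. By Fact \ref{fact:mm}, the point $\beta^{-1}(c)$ lies on a rational curve whose $A$-degree is bounded independently of $c$. This curve is not contracted by $\beta$, because $\beta$ is an isomorphism near $\beta^{-1}(c)$. Its image is thus a rational curve through $c$ of bounded $H$-degree. By Fact \ref{fact:closed}, every point of $C$ lies on a rational curve.
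\end{proof}

\begin{lemma}\label{lem:upper}
In Setup \ref{setup}, let $f$ be $H$-minimal at $x$, and let $t\in\PP^1$ be such that $f(t)\ne x$. Then the fiber of $\ev_t\colon\Hom(\PP^1,X;x)\to X$ through $[f]$ has dimension at most $1$ at $[f]$. In particular,
$$\dim_{[f]}\Hom(\PP^1,X;x)\le n+1.$$
\end{lemma}

\begin{proof}
Otherwise, Fact \ref{fact:bb} gives a reducible or non-reduced effective cycle of rational curves of total degree $H\cdot f$ that passes through $x$. Since $H$ is ample, a component through $x$ has degree smaller than $H\cdot f$. This contradicts the minimality of $f$.
\end{proof}

We now compare this upper bound with a lower bound computed on $Y$.

\begin{lemma}\label{lem:count}
In Setup \ref{setup}, the morphism $\beta$ is an isomorphism over a neighborhood of $x$. Moreover, if $f$ is $H$-minimal at $x$ and $g\colon\PP^1\to Y$ is its lift, then $-K_Y\cdot g=n+1$.
\end{lemma}

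\begin{proof}
By Lemma \ref{lem:existence}, there exists a morphism that is $H$-minimal at $x$. Let $f$ be any such morphism and let $g$ be its lift. Set $Z:=\beta^{-1}(x)_{\mathrm{red}}$ and $y:=g(0)\in Z$. Consider the closed subset
$$W:=\{([h],z)\mid h(0)=z\}\subseteq\Hom(\PP^1,Y)\times Z.$$
It is the inverse image of the diagonal of $Y\times Y$. Since $Y$ is smooth, $W$ is locally defined by $n$ equations. Fact \ref{fact:deformation} therefore gives
$$\dim_{([g],y)}W\ge-K_Y\cdot g+\dim_yZ.$$

The rule $([h],z)\mapsto[\beta\circ h]$ defines a morphism $W\to\Hom(\PP^1,X;x)$. It is injective on the open set where the image of $h$ meets $\beta^{-1}(X^\circ\setminus\{x\})$, because such an $h$ is determined by $\beta\circ h$. This open set contains $([g],y)$. By Lemma \ref{lem:upper} and assumption (b),
$$n+1\ge\dim_{[f]}\Hom(\PP^1,X;x)\ge-K_Y\cdot g+\dim_yZ\ge n+1+\dim_yZ.$$
Hence $-K_Y\cdot g=n+1$, and $y$ is an isolated point of $Z$. As $X$ is normal, Zariski's main theorem shows that $Z=\{y\}$ and that $\beta$ is an isomorphism over a neighborhood of $x$.
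\end{proof}

The computation of the Picard number in the next proof is the usual one for a complete family of rational curves through a point (see \cite[II.4.21]{Kol96}).

\begin{prop}\label{prop:fano}
In Setup \ref{setup}, the morphism $\beta$ is an isomorphism, and $X$ is a Fano manifold with Picard number one.
\end{prop}

\begin{proof}
By Lemma \ref{lem:count}, the fiber $\beta^{-1}(x)$ is a point $y$, and the curves through $y$ are the strict transforms of the curves through $x$. Fix an ample divisor $A$ on $Y$. Then $(Y,A,y)$, together with the identity of $Y$, again satisfies the assumptions of Setup \ref{setup}.

Let $g$ be $A$-minimal at $y$. By Fact \ref{fact:deformation} and (b), the point $[g]$ lies on an irreducible component of $\Hom(\PP^1,Y;y)$ of dimension at least $n+1$. All members of this component have the same degree, so they are $A$-minimal at $y$. Choose $t\in\PP^1$ with $g(t)\ne y$. By Lemma \ref{lem:upper}, the image of the component under $\ev_t$ has dimension $n$. Let $\pi\colon U\to M$, $S$ and $e\colon U\to Y$ be the objects attached to it by Fact \ref{fact:family}. Then $e$ is dominant, and hence surjective since $U$ is projective.

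Let $\Gamma\subset Y$ be any curve, and choose a curve $\Gamma'\subset U$ with $e(\Gamma')=\Gamma$. If $\Gamma'$ is a fiber of $\pi$, then $\Gamma$ is numerically equivalent to $g_*[\PP^1]$. Otherwise, let $B$ be the normalization of $\pi(\Gamma')$. The ruled surface $U\times_MB$ contains a curve that maps onto $\Gamma$. Up to numerical equivalence, this curve is a linear combination of a fiber and of the section $S\times_MB$. The section is contracted to $y$. Thus $\Gamma$ is numerically proportional to $g_*[\PP^1]$, and $Y$ has Picard number one.

Both $-K_Y$ and $\beta^*H$ have positive degree on $g$, so they are ample. In particular, $\beta$ is finite. A finite birational morphism onto a normal variety is an isomorphism.
\end{proof}

\section{Preparation for the proof of Theorem \ref{thm:intro}: recognizing projective spaces}\label{sec:recognition}

The following proposition is the concluding step of \cite{Mor79}; see also \cite[Section V.3]{Kol96}. We include the proof to make clear that it uses only the curves of least degree through one point, and that it works in every characteristic.

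\begin{prop}\label{prop:mori}
Let $X$ be a smooth projective variety of dimension $n\ge2$ with an ample divisor $H$, and let $x\in X$ be a point that lies on a rational curve. Assume that
$$f^*T_X\cong\sO_{\PP^1}(2)\oplus\sO_{\PP^1}(1)^{\oplus n-1}$$
for every $f$ that is $H$-minimal at $x$. Then $X\cong\PP^n$.
\end{prop}

\begin{proof}
Let $V$ be an irreducible component of $\Hom(\PP^1,X;x)$ whose members are $H$-minimal at $x$. For $[f]\in V$, the bundle $f^*T_X\otimes\sI_0\cong\sO(1)\oplus\sO^{\oplus n-1}$ is globally generated. By Fact \ref{fact:deformation}, $V$ is smooth of dimension $n+1$. With the notation of Fact \ref{fact:family}, the projective varieties $M$ and $U$ are thus smooth, of dimensions $n-1$ and $n$.

\medskip
\noindent\textit{Step 1.} We show that $M\cong\PP^{n-1}$. For $[f]\in V$, the differential $df\colon\sO(2)\to f^*T_X$ is nonzero, since $f$ is birational onto its image. It is therefore an isomorphism onto the summand $\sO(2)$, and it vanishes nowhere. Fix a nonzero tangent vector $v$ at $0\in\PP^1$, and consider the morphism
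$$\sigma\colon V\to T_xX\setminus\{0\},\qquad[f]\mapsto df(v).$$
Its differential at $[f]$ is the restriction map
$$H^0(\PP^1,f^*T_X\otimes\sI_0)\to f^*T_X\otimes\sI_0/\sI_0^2\cong T_xX,$$
which is surjective. Hence $\sigma$ is smooth.

Let $P\cong\PP^{n-1}$ be the space of lines in $T_xX$. The composition $V\to P$ is smooth and $G$-invariant. It descends to a smooth morphism $\tau\colon M\to P$, which is finite and \'etale for dimension reasons. Since $P$ is simply connected, $\tau$ is an isomorphism.

\medskip
\noindent\textit{Step 2.} We identify $U$. The differential of $e$ embeds $T_{U/M}|_S$ in $T_xX\otimes\sO_S$ as the pull-back under $\tau$ of the tautological subbundle. So the normal bundle of $S\cong\PP^{n-1}$ in $U$ is $\sO(-1)$. We obtain an exact sequence
$$0\to\sO_{\PP^{n-1}}\to\pi_*\sO_U(S)\to\sO_{\PP^{n-1}}(-1)\to0,$$
which splits because $H^1(\PP^{n-1},\sO(1))=0$. Therefore $U\cong\PP(\sO\oplus\sO(-1))$ is the blow-up of $\PP^n$ at a point $o$, with exceptional divisor $S$. Since $e$ contracts $S$, it induces a morphism $\gamma\colon\PP^n\to X$.

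\medskip
\noindent\textit{Step 3.} For $[f]\in V$ and $t\ne0$, the evaluation map $H^0(\PP^1,f^*T_X\otimes\sI_0)\to T_{f(t)}X$ is surjective. Hence $V\times(\PP^1\setminus\{0\})\to X$ is smooth, and $\gamma$ is \'etale away from $o$. The locus where $\gamma$ is not \'etale is the zero set of its Jacobian, so it is empty or of pure codimension one. As $n\ge2$, it is empty. Thus $\gamma$ is a finite \'etale cover, and
$$1=\chi(\PP^n,\sO_{\PP^n})=\deg\gamma\cdot\chi(X,\sO_X).$$
It follows that $\gamma$ is an isomorphism.
\end{proof}

Over the complex numbers, the splitting type is not needed.

\begin{prop}\label{prop:complex}
In Setup \ref{setup}, if $k=\mathbb{C}$, then $X\cong\PP^n$.
\end{prop}

\begin{proof}
By Proposition \ref{prop:fano}, $X=Y$ is a Fano manifold, and hence it is uniruled. Apply Fact \ref{fact:closed} to the ample divisor $-K_X$. The union of the rational curves of anticanonical degree at most $n$ is closed, and by (b) it does not contain $x$. So it does not contain a general point, and Fact \ref{fact:cmsb} applies.
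\end{proof}

\section{Proof of Theorem \ref{thm:intro}}\label{sec:proof}

If $n=1$, the hypothesis of Theorem \ref{thm:intro} says that $X$ is a smooth curve with $\deg T_X>0$, so that $X\cong\PP^1$. For $n\ge2$, Theorem \ref{thm:intro} is the case $r=1$ of the following result.

\begin{thm}\label{thm:main}
Let $X$ be a normal projective variety of dimension $n\ge2$, and let $x\in X$. Assume that $X$ is smooth, or that $k$ has characteristic zero and $x$ is a smooth point or an isolated singular point. Let $1\le r\le n-1$ be an integer such that
$$\eps(\wedge^rT_X;x)>r-1.$$
Then $X$ is a Fano manifold with Picard number one. If moreover $r=1$, or $r\le n-2$, or $k=\mathbb{C}$, then $X\cong\PP^n$.
\end{thm}

\begin{proof}
If $X$ is smooth, let $\beta\colon Y\to X$ be the identity. Otherwise, let $\beta$ be the resolution of Fact \ref{fact:resolution}. In both cases there is a morphism
$$\alpha\colon\beta^*(\wedge^rT_X)\to\wedge^rT_Y,$$
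and both $\alpha$ and $\beta$ are isomorphisms over a punctured neighborhood of $x$. Fix an ample divisor $H$ on $X$.

\medskip
\noindent\textit{Step 1.} We check the assumptions of Setup \ref{setup}. Let $C$ be a curve through $x$, let $\nu\colon B\to C$ be its normalization, and let $g\colon B\to Y$ be the lift of $\nu$. Then $\alpha$ induces a generically surjective morphism
$$\nu^*(\wedge^rT_X)\to\wedge^rg^*T_Y.$$
Since $\eps(\wedge^rT_X;x)>0$, Lemma \ref{lem:degree} gives
$$\binom{n-1}{r-1}(-K_Y\cdot\widetilde C)=\deg\wedge^rg^*T_Y>0.$$
This proves (a).

Now assume that $C$ is rational, and write $g^*T_Y\cong\bigoplus_{i=1}^n\sO_{\PP^1}(a_i)$ with $a_1\ge\cdots\ge a_n$. The differential of $g$ is nonzero, so $a_1\ge2$. The bundle $\wedge^rg^*T_Y$ has an invertible quotient of degree
$$s:=a_{n-r+1}+\cdots+a_n.$$
By Lemma \ref{lem:degree}, we have $s>r-1$, and hence $s\ge r$. In particular, $a_i\ge1$ for all $i\le n-r+1$. Since $r\le n-1$, the term $a_1$ does not occur in $s$. Therefore
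\begin{equation}\label{eq:degree}
-K_Y\cdot\widetilde C=a_1+\sum_{i=2}^{n-r}a_i+s\ge2+(n-r-1)+r=n+1.
\end{equation}
This proves (b).

\medskip
\noindent\textit{Step 2.} By Proposition \ref{prop:fano}, $\beta$ is an isomorphism and $X$ is a Fano manifold with Picard number one. If $k=\mathbb{C}$, then $X\cong\PP^n$ by Proposition \ref{prop:complex}.

\medskip
\noindent\textit{Step 3.} Let $k$ be arbitrary, and assume that $r=1$ or $r\le n-2$. Let $f$ be $H$-minimal at $x$, and apply Step 1 to its image. By Lemma \ref{lem:count}, equality holds in \eqref{eq:degree}. Thus $a_1=2$, $s=r$, and $a_i=1$ for $2\le i\le n-r$.

If $r=1$, then $a_n=s=1$. If $r\le n-2$, then $a_{n-r}=1$, so each of the $r$ terms of $s$ is at most $1$. As their sum is $r$, they are all equal to $1$. In both cases,
$$f^*T_X\cong\sO_{\PP^1}(2)\oplus\sO_{\PP^1}(1)^{\oplus n-1}.$$
The point $x$ lies on a rational curve by Lemma \ref{lem:existence}, and Proposition \ref{prop:mori} gives $X\cong\PP^n$.
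\end{proof}

\begin{rem}
For smooth $X$ and $r=1$, the proof uses only that $T_X$ is ample on every curve through $x$. No uniform bound is needed.
\end{rem}

The results of Section \ref{sec:count} have the following consequences for the anticanonical class.

\begin{cor}\label{cor:cmsb}
Let $X$ be a uniruled complex projective manifold of dimension $n\ge2$, and let $x\in X$ be any point. If $-K_X\cdot C\ge n+1$ for every rational curve $C$ through $x$, then $X\cong\PP^n$.
\end{cor}

\begin{proof}
By Fact \ref{fact:closed}, every point of $X$ lies on a rational curve. So the assumptions of Setup \ref{setup} hold with $\beta$ the identity, and Proposition \ref{prop:complex} applies.
\end{proof}

\begin{cor}\label{cor:bs}
Let $X$ be a smooth projective variety of dimension $n\ge2$, defined over $\mathbb{C}$ or over an algebraically closed field of positive characteristic. If $\eps(\sO_X(-K_X);x)>n$ for some $x\in X$, then $X\cong\PP^n$.
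\end{cor}

\begin{proof}
Every curve through $x$ has anticanonical degree at least $n+1$. Hence $X$ is a Fano manifold by Proposition \ref{prop:fano}. For Fano manifolds, the statement is \cite[Theorem 1.7]{BS09} over $\mathbb{C}$, and the main theorem of \cite{Zhu} in positive characteristic.
\end{proof}

We end with two applications of Theorem \ref{thm:intro} to subsheaves of the tangent bundle. By Example \ref{ex:special}, the condition $x\notin D$ in the first one cannot be removed.

\begin{cor}
Let $X$ be a smooth projective variety of dimension $n$, and let $D\ne0$ be a reduced divisor with simple normal crossings. If $\eps(T_X(-\log D);x)>0$ for some $x\in X\setminus D$, then $X\cong\PP^n$ and $D$ is a hyperplane.
\end{cor}

\begin{proof}
Lemma \ref{lem:quotient} gives $\eps(T_X;x)>0$, so that $X\cong\PP^n$. By Lemma \ref{lem:degree}, the restriction of $T_X(-\log D)$ to a line through $x$ is ample. Its degree $n+1-\deg D$ is therefore at least $n$.
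\end{proof}

\begin{cor}
Let $X$ be a complex projective manifold, and let $\sF\subseteq T_X$ be a possibly singular foliation of rank $q\ge1$. Let $x$ be a point at which $\sF$ is regular and $\eps(\sF;x)>0$. Then the leaf through $x$ is algebraic, and the normalization of its closure is isomorphic to $\PP^q$.
\end{cor}

\begin{proof}
The singular locus of $\sF$ has codimension at least two and does not contain $x$. A general complete intersection curve $C$ through $x$ is thus smooth and avoids this locus. By Lemma \ref{lem:degree}, $\sF|_C$ is ample. When a foliation is regular and ample along a complete curve, the leaf through every point of the curve is algebraic. This is a theorem of Bogomolov--McQuillan and Bost; see \cite[Theorem 1]{KST07}.

Let $L$ be the closure of the leaf through $x$, and let $\nu\colon\widetilde L\to L$ be its normalization. Near $x$, the variety $L$ is a finite union of pairwise disjoint local leaves, so it is smooth at $x$. Local sections of $\sF$ are tangent to $L$, and they lift to $\widetilde L$ by \cite{Sei66}. We obtain a morphism $\nu^*\sF\to T_{\widetilde L}$, which is an isomorphism near $\widetilde x:=\nu^{-1}(x)$. Curves through $\widetilde x$ map birationally onto curves through $x$, with the same multiplicity. Lemma \ref{lem:quotient} then gives $\eps(T_{\widetilde L};\widetilde x)\ge\eps(\sF;x)>0$. By Theorem \ref{thm:intro}, we have $\widetilde L\cong\PP^q$.
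\end{proof}

\begin{thebibliography}{CMSB02}

\bibitem[BS09]{BS09}
T.~Bauer and T.~Szemberg, \emph{Seshadri constants and the generation of jets}, J. Pure Appl. Algebra \textbf{213} (2009), 2134--2140.

\bibitem[Cha22]{Cha22}
C.-W.~Chang, \emph{The Seshadri constants of tangent sheaves on toric varieties}, arXiv:2211.17172.

\bibitem[CMSB02]{CMSB02}
K.~Cho, Y.~Miyaoka and N.~I.~Shepherd-Barron, \emph{Characterizations of projective space and applications to complex symplectic manifolds}, Higher dimensional birational geometry (Kyoto, 1997), Adv. Stud. Pure Math., vol.~35, 2002, 1--88.

\bibitem[Deb01]{Deb01}
O.~Debarre, \emph{Higher-dimensional algebraic geometry}, Universitext, Springer, 2001.

\bibitem[FM21]{FM21}
M.~Fulger and T.~Murayama, \emph{Seshadri constants for vector bundles}, J. Pure Appl. Algebra \textbf{225} (2021), 106559.

\bibitem[GKK10]{GKK10}
D.~Greb, S.~Kebekus and S.~J.~Kov\'acs, \emph{Extension theorems for differential forms and Bogomolov--Sommese vanishing on log canonical varieties}, Compos. Math. \textbf{146} (2010), 193--219.

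\bibitem[Hac00]{Hac00}
C.~D.~Hacon, \emph{Remarks on Seshadri constants of vector bundles}, Ann. Inst. Fourier \textbf{50} (2000), 767--780.

\bibitem[Keb02]{Keb02}
S.~Kebekus, \emph{Characterizing the projective space after Cho, Miyaoka, Mori and Shepherd-Barron}, Complex geometry (G\"ottingen, 2000), Springer, 2002, 147--155.

\bibitem[KST07]{KST07}
S.~Kebekus, L.~Sol\'a Conde and M.~Toma, \emph{Rationally connected foliations after Bogomolov and McQuillan}, J. Algebraic Geom. \textbf{16} (2007), 65--81.

\bibitem[Kol96]{Kol96}
J.~Koll\'ar, \emph{Rational curves on algebraic varieties}, Ergeb. Math. Grenzgeb. (3), vol.~32, Springer, 1996.

\bibitem[LZ18]{LZ18}
Y.~Liu and Z.~Zhuang, \emph{Characterization of projective spaces by Seshadri constants}, Math. Z. \textbf{289} (2018), 25--38.

\bibitem[MM86]{MM86}
Y.~Miyaoka and S.~Mori, \emph{A numerical criterion for uniruledness}, Ann. of Math. (2) \textbf{124} (1986), 65--69.

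\bibitem[Mor79]{Mor79}
S.~Mori, \emph{Projective manifolds with ample tangent bundles}, Ann. of Math. (2) \textbf{110} (1979), 593--606.

\bibitem[Sei66]{Sei66}
A.~Seidenberg, \emph{Derivations and integral closure}, Pacific J. Math. \textbf{16} (1966), 167--173.

\bibitem[Sie18]{Sie18}
P.~Sieder, \emph{Varieties with ample tangent sheaves}, Manuscripta Math. \textbf{157} (2018), 257--261.

\bibitem[Zhu17]{Zhu}
Z.~Zhuang, \emph{Fano varieties with large Seshadri constants in positive characteristic}, arXiv preprint, 2017.

\end{thebibliography}

\end{document}
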